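\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{define}[thm]{Definition}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\tn}{|\!|\!|}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Rea}{\operatorname{Re}}

\begin{document}
\title[Blow-up for the Hall-MHD equations]{Finite-time blow-up for the $2\frac12$D Hall-MHD equations with magnetic diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

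\begin{abstract}
The inviscid Hall-magnetohydrodynamics (Hall-MHD) equations with magnetic diffusion are locally well-posed in Sobolev spaces. This paper shows that their smooth solutions can blow up in finite time, with full Laplacian diffusion and no external force, already in two and a half dimensions, where the Euler equations are globally regular. The data are smooth and have finite energy, and they can be taken close to any given data in low norms. The Hall term creates an instability of Rayleigh--Taylor type between the planar vorticity and the third component of the velocity, and we iterate this instability on an infinite sequence of scales. The main tool is an estimate for the linearized equations about a rapidly oscillating shear, in spaces of analytic functions. It allows every correction to be solved forward in time.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Hall-magnetohydrodynamics (Hall-MHD) equations with magnetic diffusion and without viscosity,
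\begin{equation}\label{HMHD}
\left\{
\begin{array}{l}
\partial_t u+u\cdot\nabla u+\nabla p=B\cdot\nabla B,\\
\partial_t B+u\cdot\nabla B+\nabla\times((\nabla\times B)\times B)-\Delta B=B\cdot\nabla u,\\
\nabla\cdot u=0,\quad \nabla\cdot B=0,\\
u(x,0)=u_0(x),\quad B(x,0)=B_0(x).
\end{array}
\right.
\end{equation}
We work in two and a half dimensions ($2\frac12$D). That is, $x\in\R^2$, the velocity $u$ and the magnetic field $B$ take values in $\R^3$, and $\nabla=(\partial_1,\partial_2,0)$. Any positive resistivity and nonzero Hall coefficient can be reduced to (\ref{HMHD}) by scaling.

The Hall-MHD equations were derived from kinetic models in \cite{ADFL}, and local classical solutions were constructed in \cite{CDL}. Chae, Wan and Wu \cite{CWW} proved local well-posedness in $H^\sigma(\R^d)$, $\sigma>1+\frac d2$, with $-\Delta$ replaced by $(-\Delta)^\alpha$ for any $\alpha>\frac12$. Jeong and Oh \cite{JO} proved ill-posedness for $\alpha<\frac12$, and Chae and Weng \cite{CW} found singularities in the absence of magnetic diffusion. For the viscous $2\frac12$D system there are results on small data \cite{BK,DT}, on partial regularity \cite{CWo} and on hyperdiffusion \cite{RY}.

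\vskip .1in
We ask whether the Hall term can cause a singularity in spite of the diffusion. In three dimensions the system contains the Euler equations as the case $B=0$, and these are now known to blow up \cite{OAI,Zh,ABC}. That says nothing about the Hall term. The $2\frac12$D setting isolates its effect. Here the solutions with $B=0$ are global. Without the Hall term, the planar system is globally regular for every $\alpha>1$ \cite{CWY}, and the case $\alpha=1$ is a well-known open problem.

A short calculation shows what the Hall term changes. Let $U=(u,B)$ be a solution and let $X(a,t)$ be the flow of $(u_1,u_2)$. Along the trajectory $X(0,t)$, set
$$
A=(\partial_ju_i)_{1\le i,j\le2},\qquad g=\nabla u_3,\qquad \beta=(B_1,B_2).
$$
We regard planar vectors as elements of $\R^3$, and write $k^\perp=(-k_2,k_1)$ and $z\otimes k=zk^T$. Perturb $u$ by
$$
\lambda^{-1}z\,\sin\big(\lambda k\cdot(x-X(0,t))\big),\qquad z=\Omega\,\frac{k^\perp}{|k|^2}+We_3,\qquad \lambda\gg1 .
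$$
The diffusion and the Hall term are both of second order, and together they determine the magnetic perturbation from $z$. With $m=\beta\cdot k$, the resulting Lorentz force has amplitude $-m^2(|k|^2-m\,k\times)^{-1}z$. To leading order,
\begin{equation}\label{wave}
\dot k=-A^Tk,\qquad \dot\Omega=-d\,\Omega+c\,W,\qquad \dot W=-d\,W+\kappa\,\Omega,
\end{equation}
where
\begin{equation}\label{coef}
d=\frac{m^2}{|k|^2+m^2},\qquad c=\frac{m^3}{|k|^2+m^2},\qquad \kappa=-\frac{c+g\cdot k^\perp}{|k|^2}.
\end{equation}
Without the Hall term the coefficient $c$ is absent, and the vorticity amplitude $\Omega$ can only decay. With it, $u_3$ acts like a buoyancy, and a large gradient $g$ makes the perturbation grow exponentially.

\vskip .1in
This paper turns that instability into a singularity. Let $H^\infty=\bigcap_\sigma H^\sigma(\R^2)$.

\begin{thm}\label{main}
Let $(\bar u_0,\bar B_0)\in H^\infty$ be divergence-free, let $0<\gamma<1$ and let $\varepsilon>0$. Then there is a divergence-free pair $(u_0,B_0)\in H^\infty$ with
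$$
\|u_0-\bar u_0\|_{H^\gamma\cap C^\gamma}+\|B_0-\bar B_0\|_{H^{1+\gamma}\cap C^{1+\gamma}}<\varepsilon
$$
such that the smooth solution of (\ref{HMHD}) has maximal time of existence $T^*<\varepsilon$, and
$$
\int_0^{T^*}\|\nabla u(t)\|_{L^\infty}\,dt=\infty .
$$
In addition, for every $0<\gamma'<1$,
$$
\sup_{0\le t<T^*}\big(\|u(t)\|_{C^{\gamma'}}+\|B(t)\|_{C^{1+\gamma'}}\big)<\infty .
$$
\end{thm}

Thus the local theorem of \cite{CWW} cannot be made global for $d=2$ and $\alpha=1$. Theorem \ref{main} does not cover the viscous system, the equation for $B$ alone, or other values of $\alpha$.

\vskip .1in
The proof builds a cascade in which each oscillation amplifies the next. Cascades of this kind were introduced for forced equations by C\'ordoba and Mart\'inez-Zoroa \cite{CM}, and developed in \cite{CLM,AB}. Rayleigh--B\'enard instability was used to produce singularities from $C^{1,\gamma}$ data in \cite{EP}. From \cite{OAI,Zh} we take the plan of constructing exact solutions, by expansions of very high order, whose data converge in $H^\infty$. Systems like (\ref{wave}), with $c$ linear in $k$, drive the recent constructions for the axisymmetric Euler and ideal MHD equations \cite{SWZ,DY}, and that of Chen, Hou and Xiang for the Boussinesq equations (see the account in \cite{SWZ}). There, as here, a shear turns the wave vector so that the vorticity returns toward zero.

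In \cite{OAI,SWZ,DY} the instabilities of the earlier oscillations are controlled by a boundary value problem in time for the particle displacement. Its coercivity comes from a one-sided bound on the pressure Hessian. The equations (\ref{HMHD}) are irreversible, the effective Lorentz force is nonlocal, and we know of no such structure for them. We solve everything forward in time instead, using two observations.

First, a shear of frequency $\lambda$ and amplitude about $\lambda^{-1}$ does not increase the growth rate of perturbations that vary slowly along its wave fronts. The mean flow generated by the next oscillation is of this type if its envelope is elongated along those fronts.

Second, the coefficient $c$ vanishes to third order at $m=0$. This lets us tune each oscillation so that $\Omega$ nearly vanishes at a time when $m=0$. The scales can then be separated so widely that all older oscillations are handled by a crude energy estimate.

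\vskip .1in
Section \ref{sec:ode} analyzes (\ref{wave}). Section \ref{sec:lin} proves the estimates for the linearized equations. Section \ref{sec:wkb} turns a solution of (\ref{wave}) into an exact solution of (\ref{HMHD}), and Section \ref{sec:main} proves Theorem \ref{main}. The spaces of analytic functions are defined in the appendix.

\section{Amplification of waves}\label{sec:ode}

This section shows that a suitably tuned oscillation amplifies another one of the same kind. Let $N_0$ be large and, for $n\ge0$, set
\begin{gather*}
N_{n+1}=\exp(N_n^{1/3}),\qquad M_n=e^{(\log N_n)^{3/4}},\qquad L_n=e^{(\log N_n)^{6/5}},\\
K_n=e^{(\log N_n)^{7/5}},\qquad \lambda_n=e^{(\log N_n)^{3/2}} .
\end{gather*}
All statements involving these numbers hold once $N_0$ exceeds a threshold independent of $n$. Each term of the list
$$
\lambda_{n-1},\quad M_n,\quad N_n,\quad L_n,\quad K_n,\quad \lambda_n
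$$
exceeds any fixed power of the preceding one. Also
$$
\log M_{n+1}=N_n^{1/4},\qquad \log L_{n+1}=N_n^{2/5},\qquad \log\lambda_{n+1}=N_n^{1/2}.
$$

A \emph{wave over $U$} is a solution $(k,\Omega,W)$ of (\ref{wave}) with $k\neq0$. We denote by $\Phi(t,t')$ the propagator of its linear system for $(\Omega,W)$. For a solution $U_n$ we write $A_n,g_n,\beta_n$ in place of $A,g,\beta$.

\begin{define}\label{tuned}
Let $n\ge1$ and $M_n^{-1}\le t_n\le1$. A wave over $U_{n-1}$ on $[0,t_n]$ is \emph{$n$-tuned} if the following hold.
\begin{enumerate}
\item[(T1)] $|k|^{\pm1}\le L_{n-1}$. There is a continuous nondecreasing $w>0$ with $|(\Omega,W)(0)|\le w(0)$, $w(t_n)\le M_nN_n^{16}$ and
$$
\|\Phi(t,t')\|\le L_{n-1}\,w(t)/w(t')\qquad\mbox{for } t'\le t.
$$
\item[(T2)] $\Omega(t_n)=-N_n^7$, $W(t_n)=N_n^{16}$, and $\Omega\ge-3N_n^7$ on $[0,t_n]$.
\item[(T3)] $m(t_n)=0$, $(\beta_{n-1}\cdot k^\perp)(t_n)\ge M_n^{-1}$, and $\dot m\ge M_n^{-1}$ on $[t_n-M_n^{-1},t_n]$.
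\end{enumerate}
A solution $U_n$ \emph{carries} this wave if, on $[0,t_n]$,
\begin{align}
&\Big|A_n-A_{n-1}-\Omega\,\frac{k^\perp\otimes k}{|k|^2}\Big|+|g_n-g_{n-1}-Wk|\notag\\
&\qquad\qquad+|\beta_n-\beta_{n-1}|+|\dot\beta_n-\dot\beta_{n-1}|\le\lambda_n^{-1/3}.\label{carry}
\end{align}
\end{define}

\begin{prop}\label{ode}
Assume that $U_n$ carries an $n$-tuned wave over $U_{n-1}$, and that
\begin{equation}\label{old}
|A_{n-1}|+|g_{n-1}|+|\beta_{n-1}|+|\dot\beta_{n-1}|\le M_n\qquad\mbox{on }[0,t_n].
\end{equation}
Then there is an $(n+1)$-tuned wave over $U_n$ with
$$
t_n-N_n^{-2}\le t_{n+1}<t_n,\qquad w(0)\le\exp(-N_n^{3/4}).
$$
\end{prop}

\begin{proof}[Proof of Proposition \ref{ode}]
Write $N=N_n$, $M=M_n$ and $s=t-t_n$. In this proof $f\lesssim h$ means $f\le M^Ch$ with an absolute constant $C$, and $f=O(h)$ means $|f|\lesssim h$. We write $f\asymp h$ if $f=\theta h$ with $M^{-C}\le\theta\le M^C$. Factors $M^C$ are smaller than any fixed positive power of $N$.

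Let $(\nu,\Omega_-,W_-)$ be the given wave, and set $\mu=\beta_{n-1}\cdot\nu$ and $S=\Omega_-/|\nu|^2$. The coefficients of its system are $O(1)$. By (T1) and (T2),
\begin{equation}\label{Sglob}
|S|+|W_-|\lesssim N^{16},\qquad -S\lesssim N^7
\end{equation}
on the whole interval. By (T2) and (T3) there is $\ell\asymp1$ such that, on $[-\ell,0]$,
$$
\dot\mu\asymp1,\qquad \mu\asymp s,\qquad \beta_{n-1}\cdot\nu^\perp\asymp1,\qquad W_-\asymp N^{16}.
$$
Integrating the equation for $\Omega_-$ backward from $s=0$ gives, on $[-\ell,0]$,
\begin{equation}\label{Sloc}
S\asymp\Psi-N^7,\qquad\mbox{where $\Psi$ is decreasing and } \Psi\asymp N^{16}s^4 .
\end{equation}

\vskip .1in
\emph{Step 1. The wave vector.} Let $\tau\in[N^{-3.1},N^{-2.9}]$ be a parameter. Let $k$ solve $\dot k=-A_n^Tk$, with $k=\nu^\perp/|\nu|^2$ at $s=-\tau$. If $A_n$ is replaced by the trace-free matrix $A_{n-1}+S\,\nu^\perp\otimes\nu$, then $\nu$ is a solution, and the solution with our data is
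$$
k^0=\frac{\nu^\perp}{|\nu|^2}+\zeta\nu,\qquad \dot\zeta=-S+O(1),\qquad \zeta(-\tau)=0 .
$$
The pair $\nu,k^0$ has determinant one and entries $O(N^{16})$. By (\ref{carry}) and Gronwall's inequality, $\|k-k^0\|_{C^1}\le\lambda_n^{-1/4}$. Hence the quantities (\ref{coef}) for the new wave satisfy
\begin{equation}\label{new}
\begin{gathered}
|k|^2\asymp1+\zeta^2,\qquad m=m_0+\zeta\mu,\qquad c\asymp\frac{m^3}{1+\zeta^2},\\
|k|^2\kappa=W_-+O(1+|\zeta|).
\end{gathered}
\end{equation}
Here $m_0$ and $\dot m_0$ are $O(1)$, and $m_0\asymp1$ on $[-\ell,0]$. By (\ref{Sloc}) there is $\sigma\asymp N^{-9/4}$ such that
\begin{equation}\label{zeta}
\dot\zeta\asymp N^7,\qquad \zeta\asymp N^7(s+\tau)\qquad\mbox{on }[-\sigma,0].
\end{equation}
Moreover $|\zeta|\lesssim N^6$ on $[-N^{-2},0]$, so that $\kappa\asymp N^{16}/(1+\zeta^2)$ there.

\vskip .1in
\emph{Step 2. The zeros of $m$.} On $[-\tau,0]$ we have $\zeta\mu\asymp-N^7(s+\tau)|s|$, and $N^7\tau^2\ge N^{0.8}$. So $m$ is positive at both ends and negative at the midpoint. Each zero lies at a distance $\asymp(N^7\tau)^{-1}\le\tau N^{-0.8}$ from one of the ends. The derivative
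$$
\dot m=\dot m_0+\dot\zeta\mu+\zeta\dot\mu
$$
is $\asymp-N^7\tau$ within $\tau N^{-1/2}$ of the left end, and $\asymp N^7\tau$ within $\tau N^{-1/2}$ of the right end. Thus $m$ has exactly two zeros $s_2<s_3$ in $[-\tau,0]$. Both are simple, and
$$
\zeta(s_2)\asymp\tau^{-1},\qquad \zeta(s_3)\asymp N^7\tau .
$$

Next, (\ref{Sloc}) gives $\zeta(-N^{-2})\asymp N^6$, hence $m(-N^{-2})<0$. Let $s_1$ be any zero of $m$ in $(-N^{-2},-\tau)$. Then $\zeta(s_1)\asymp|s_1|^{-1}>0$, so $s_1<-\sigma$. Since $\zeta(-\sigma)\asymp-N^7\sigma$ and $\Psi$ is decreasing, integration over $[s_1,-\sigma]$ yields
$$
(\Psi(s_1)-N^7)\,|s_1|\gtrsim N^7\sigma .
$$
Either $\Psi(s_1)\ge2N^7$ or $|s_1|\lesssim\sigma$. In both cases $1-N^7/\Psi\gtrsim1$ at $s_1$, and therefore on $[-\ell,s_1]$. On this interval $\dot\zeta\asymp-N^{16}s^4$.

In particular, at $s_1$ we have $\dot\zeta\mu\gtrsim N^{19/4}$, while $\dot m_0+\zeta\dot\mu=O(N^{9/4})$. So $\dot m>0$ at every such zero, and $s_1$ is unique. The three simple zeros $s_1,s_2,s_3$ depend continuously on $\tau$. Using (\ref{Sglob}) for $s\le-\ell$, we also obtain
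\begin{equation}\label{past}
\zeta\asymp\widehat\zeta:=|s_1|^{-1}+N^{16}s^4(s_1-s)\qquad\mbox{for all }s\le s_1 .
\end{equation}

\vskip .1in
\emph{Step 3. The amplitude.} Since $0\le d\le1$, the damping only contributes a bounded scalar factor. We therefore solve
\begin{equation}\label{y}
\dot y_1=c\,y_2,\qquad \dot y_2=\kappa\,y_1,\qquad y(s_1)=(1,1),
\end{equation}
and treat three intervals separately.

For $s\le s_1$, (\ref{new}) and (\ref{past}) give $|c|\lesssim\widehat\zeta|s|^3$ and $|\kappa|\lesssim N^{16}\widehat\zeta^{-2}$. The function $\varrho=N^{-8}(\widehat\zeta|s|)^{3/2}$ is decreasing and lies between $N^{-8}$ and $N^{17}$. For any solution of the system in (\ref{y}), the quantity $|y_1|+\varrho|y_2|$ thus grows at a rate at most
$$
h(s)=M^C\big(|s|(s_1-s)\big)^{-1/2},\qquad \int_{-t_n}^{s_1}h\,ds\le N^{1/5}.
$$
So the propagator from $s'$ to $s$ is bounded by $N^C\exp\int_{s'}^sh$. The same bound holds for its inverse, because its determinant is one.

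On $[s_1,s_2]$ we have $c\ge0$ and $\kappa>0$. Hence $y_1,y_2$ are positive and increasing. The inequalities $(y_1/y_2)'\le c$ and $(y_2/y_1)'\le\kappa$ show that their ratio lies between $N^{-17}$ and $N^{17}$. The propagator from $s'$ to $s$ has nonnegative entries and maps $y(s')$ to $y(s)$. It is therefore bounded by $N^Cy_2(s)/y_2(s')$.

The ratio $\phi=N^8y_1/y_2$ satisfies
\begin{equation}\label{ric}
\dot\phi=N^8c-N^{-8}\kappa\,\phi^2 .
\end{equation}
By (\ref{zeta}) we may use $\zeta$ as the variable on $[-\sigma,s_2]$, and then
$$
\frac{d\phi}{d\zeta}=\frac{N}{1+\zeta^2}\,(\theta_1-\theta_2\phi^2),\qquad
\frac{d\log y_2}{d\zeta}\asymp\frac{N\phi}{1+\zeta^2},
$$
with $\theta_1\asymp m^3$ and $\theta_2\asymp1$. For $-1\le\zeta\le N^2$ we have $|\zeta\mu|\lesssim N^{-0.9}$, so $\theta_1\asymp1$. Comparison with Riccati equations with constant coefficients gives $\phi\asymp1$ for $0\le\zeta\le N^2$, whatever the positive value of $\phi$ at $\zeta=-1$. For $N^2\le\zeta\le\zeta(s_2)$ we have $0\le\theta_1\lesssim1$, so $\phi$ changes by $O(N^{-1})$. Consequently,
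\begin{equation}\label{gain}
\phi(s_2)\asymp1,\qquad \log y_2(s_2)\gtrsim N .
\end{equation}

On $[s_2,s_3]$ we have $c\le0$ and $|c|\lesssim N^7\tau^4$, with $|c|\asymp N^7\tau^4$ on the middle third. Thus
$$
\int_{s_2}^{s_3}N^8|c|\,ds\asymp N^{15}\tau^5\le N^{1/2},\qquad
\int_{s_2}^{s_3}N^{-8}\kappa\,ds\lesssim\frac N{\zeta(s_2)}\lesssim N^{-1.9}.
$$
The product of these integrals is small. So the propagator on this interval is bounded by $N^C$, $y_2=y_2(s_2)(1+O(N^{-1.4}))$, and $\phi=O(N^{1/2})$. By (\ref{ric}),
$$
\phi(s_3)=\phi(s_2)-\int_{s_2}^{s_3}N^8|c|\,ds+O(N^{-0.9}).
$$
This is positive for $\tau=N^{-3.1}$ and less than $-1$ for $\tau=N^{-2.9}$. By continuity we can fix $\tau$ so that
$$
y_1(s_3)/y_2(s_3)=-N_{n+1}^{-9}.
$$

\vskip .1in
\emph{Step 4. Conclusion.} Set $t_{n+1}=t_n+s_3$ and
$$
(\Omega,W)=\Lambda\,e^{\int_s^{s_3}d}\,(y_1,y_2),\qquad \Lambda=N_{n+1}^{16}/y_2(s_3).
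$$
By (\ref{gain}), $\Lambda M_{n+1}\le\exp(-N^{3/4})$. Let $w$ be $\frac12\Lambda M_{n+1}$ times the function equal to $\exp(-\int_s^{s_1}h)$, $y_2(s)$ and $y_2(s_2)$ on the three successive intervals. Step 3 and $\log M_{n+1}=N^{1/4}$ give (T1) and the bound on the initial value of $w$.

We have $|\Omega|\le1$ for $s\le s_1$ and $\Omega>0$ on $[s_1,s_2]$, while $y_1$ decreases on $[s_2,s_3]$. This gives (T2). Finally, (T3) follows from Step 2 and from $\beta_n\cdot k^\perp=\zeta\,\beta_{n-1}\cdot\nu^\perp+O(1)$.
\end{proof}

\section{Estimates for the linearized equations}\label{sec:lin}

This section solves the linearized equations about a rapidly oscillating shear, with a growth rate that does not depend on the shear. The gauge $|\cdot|_*$, the derivatives $\partial_*$, the domains $\cT_r,\cC_r$ and the spaces $\cX,\cY$ are defined in the appendix. They depend on a unit vector $\xi$ and a frequency $\lambda$.

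Let $U=(u,B)$ be a pair of smooth real divergence-free fields on $\R^2\times[0,T]$, $T\le1$. It need not be a solution. We write all functions in the labels $a$ of its flow $X$. Let $F=\nabla_aX$, extended to $\R^3$ by $Fe_3=e_3$, and let $E=F^{-1}$. The material derivative becomes $\partial_t$, and $\nabla$ becomes $D=E^T\nabla_a$. Since $\det F=1$, we have $D_if=\partial_j(E_{ji}f)$. We assume that, for some $P,L\ge2$,
\begin{equation}\label{base}
\begin{gathered}
|\nabla u|+|B|+|\nabla B|\le P\quad\mbox{on }\R^2\times[0,T],\\
\fc_U:=(F,Du,B,DB)\mbox{ is holomorphic, with }|\fc_U|\le L,\mbox{ for }|\Ima a|<L^{-1}.
\end{gathered}
\end{equation}
We write $f\preceq h$ if $f\le L^Ch$. The exponent $C$ depends at most on the exponents implicit in the hypotheses.

The Hall term equals $\nabla\times(B\cdot\nabla B)$. So adding a divergence-free pair $Z=(v,b)$ to $U$ changes the error in (\ref{HMHD}) by $\cL Z+Q(Z,Z)$, where
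\begin{align*}
(\cL Z)_1&=\partial_tv+v\cdot Du-B\cdot Db-b\cdot DB,\\
(\cL Z)_2&=\partial_tb-D^2b+D\times(B\cdot Db+b\cdot DB)\\
&\qquad+v\cdot DB-B\cdot Dv-b\cdot Du,\\
Q(Z,Z')&=\big(v\cdot Dv'-b\cdot Db',\ \ v\cdot Db'-b\cdot Dv'+D\times(b\cdot Db')\big).
\end{align*}
Here $D^2=D\cdot D$. Equations and errors are understood up to a pressure term $(Dq,0)$. We put $V=Ev$, so that $D\cdot v=0$ reads $\partial_\parallel V_\parallel+\partial_\perp V_\perp=0$.

A \emph{layer on $\cC_r$} is a real divergence-free pair $Z^\sharp=(v^\sharp,b^\sharp)$, holomorphic on $\cC_r$, such that
\begin{equation}\label{layer}
|v^\sharp|+|\partial_*v^\sharp|\preceq\lambda^{-1},\qquad
|V^\sharp_\perp|+|b^\sharp|+|\partial_*b^\sharp|\preceq\lambda^{-3/2}.
\end{equation}
The linearized operator about $U+Z^\sharp$ is $\cL+\cV$, where $\cV Z=Q(Z^\sharp,Z)+Q(Z,Z^\sharp)$.

\begin{prop}\label{lin}
There is an absolute constant $C_0\ge2$ with the following property. Assume (\ref{base}), set $\rho=L^{-C_0}$, and let $Z^\sharp$ be a layer on $\cC_r$ with $r\le\rho$. Assume that $\lambda$ exceeds a sufficiently large power of $L$.
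\begin{enumerate}
\item[(a)] Let $f=(f_1,f_2)$ be real, with $D\cdot f_2=0$. Then $(\cL+\cV)Z=f$ has a real divergence-free solution with $Z(0)=0$ and
$$
\|Z\|_{\cX(r-\delta)}\le\delta^{-1}\lambda\,e^{CP^2}\|f\|_{\cY(r)}\qquad\mbox{for all }0<\delta<r .
$$
\item[(b)] Let $r=\rho$. Suppose that $U+Z^\sharp$ solves (\ref{HMHD}) with an error of size at most $(\lambda e^{P^2})^{-C_1}$ in $\cY(\rho)$, where $C_1$ is a large absolute constant. Then there is $Z'$ with $Z'(0)=0$ and $\|Z'\|_{\cX(2\rho/3)}\le\lambda^{-20}$ such that $U+Z^\sharp+Z'$ is an exact solution. The sum $Z^\sharp+Z'$ is a layer on $\cC_{\rho/2}$.
\item[(c)] Let $r=\rho/2$. The flow of $U+Z^\sharp$ is $X\circ Y$, where $Y$ and $Y^{-1}$ are holomorphic on $\cT_{\rho/4}$ and
$$
|(Y^{\pm1}-a)_\parallel|\preceq\lambda^{-1},\qquad |(Y^{\pm1}-a)_\perp|\preceq\lambda^{-3/2}.
$$
In the labels of this flow, $\fc_{U+Z^\sharp}$ is holomorphic and $\preceq1$ on $\cT_{\rho/8}$.
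\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition \ref{lin}]
\emph{Step 1. The inverse of $\cL$.} Consider $\cL Z=f$ with $Z(0)=0$ and $D\cdot v=0$. In Eulerian variables, the linearized Hall term is the curl of $(\nabla\times b)\times B+(\nabla\times B)\times b$. The first of these terms is orthogonal to $\nabla\times b$. Hence
$$
\frac{d}{dt}\|Z\|_{L^2}^2+\|\nabla b\|_{L^2}^2\le CP^2\|Z\|_{L^2}^2+2\langle f,Z\rangle .
$$
In Steps 1 and 2 all norms include the time weight $e^{-CP^2t}$. The energy estimate then gives a solution operator $\cS:f\mapsto(V,b)$ from $\cY_t$ to $\cX_t$, of norm $\preceq1$ for every $t\le T$. If $D\cdot f_2=0$, then $D\cdot b$ solves a homogeneous heat equation and vanishes.

Let $\mathbb P$ be the Leray projection in the variable $a$. Multiplying the first equation by $F^T$ turns it into
$$
\partial_tV=(\mathbb PF^TF\mathbb P)^{-1}\mathbb PF^T\big(f_1-(\partial_tF)V-FV\cdot Du+B\cdot Db+b\cdot DB\big).
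$$
The entries of $E$ and $\partial_tF$ are polynomials in $\fc_U$. In the second equation we write $D^2b$, the curl and $B\cdot Dv$ in divergence form. The right sides of the two evolution equations are then maps of norm $\preceq1$ from $(L^2\times H^1)\times(L^2\times H^{-1})$ to $L^2\times H^{-1}$. They depend holomorphically on the array $\fc\in L^\infty$ in a complex ball of radius $L^{-C}$ about $\fc_U$. By a Neumann series, the solution operator $\cS(\fc)$ exists, is holomorphic in $\fc$ and has norm $\preceq1$ in a smaller ball of this type.

Denote translation by $h\in\mathbb C^2$ by a subscript. If $C_0$ is large and $|\Ima h|\le2\rho$, then $(\fc_U)_h$ lies in the corresponding ball about $(\fc_U)_{\Rea h}$. The function $h\mapsto\cS((\fc_U)_h)f_h$ is holomorphic wherever $f_h$ is, and equals $(\cS f)_h$ for real $h$. So $\cS f$ extends holomorphically, and
\begin{equation}\label{S}
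\|(\cS f)_h\|_{\cX_t}+\|([\nabla_a,\cS]f)_h\|_{\cX_t}\preceq\|f_h\|_{\cY_t}.
\end{equation}
The second bound holds because the commutator is the derivative of $\cS(\fc)$ in the direction $\nabla_a\fc_U$, and $|\nabla_a\fc_U|\preceq1$.

\vskip .1in
\emph{Step 2. Proof of (a).} We use a weighted norm of the type found in the abstract Cauchy--Kovalevskaya theorem \cite{Ni}. For $h\in\R^2$ let $\fd(h,t)=r-|h|_*-\lambda^{-1/8}t$. For divergence-free $Z$ set
$$
\tn Z\tn=\sup_{\fd(h,t)>0}\fd(h,t)\Big(\|(V,b)_{ih}\|_{\cX_t}+\lambda^{1/4}\|(V_\perp)_{ih}\|_{L^\infty(0,t;L^2)}\Big).
$$
Let $[f]$ be the corresponding supremum of $\fd(h,t)\|f_{ih}\|_{\cY_t}$. Suppose that $\tn Z\tn=1$. Cauchy's estimate and the inequality
$$
\int_0^t\fd(h,t')^{-2}\,dt'\le\lambda^{1/8}\,\fd(h,t)^{-1}
$$
show that $[(\partial_*V,0)]\preceq\lambda^{1/8}$.

Write $\cV Z=\cV_0Z+(V_\perp\partial_\perp v^\sharp,0)$. The first component of $\cV_0Z$ is
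$$
V^\sharp\cdot\nabla_av+V_\parallel\partial_\parallel v^\sharp-b^\sharp\cdot Db-b\cdot Db^\sharp .
$$
By (\ref{layer}), $|V^\sharp\cdot\nabla_av|\preceq\lambda^{-1/2}|\partial_*v|$ and $|Db^\sharp|\preceq\lambda^{-1/2}$. The second component is measured in $L^2_tH^{-1}$. It equals
$$
D\times\big(b^\sharp\times v+b\times v^\sharp+b^\sharp\cdot Db+b\cdot Db^\sharp\big),
$$
and the coefficients of $v$, $b$ and $Db$ inside the curl are $\preceq\lambda^{-1/2}$. Therefore
\begin{equation}\label{V0}
[\cV_0Z]\preceq\lambda^{-3/8},\qquad [(V_\perp\partial_\perp v^\sharp,0)]\preceq\lambda^{-1/4}.
\end{equation}

The last term needs a better estimate in the normal component. Since $V$ is divergence-free,
$$
(V_\perp\partial_\perp v^\sharp,0)=\partial_\perp G+G',\qquad G=(V_\perp v^\sharp,0),\quad G'=((\partial_\parallel V_\parallel)v^\sharp,0),
$$
and $[G]+[\partial_\parallel G]+[G']\preceq\lambda^{-7/8}$. The velocity part of $\cS G$ is divergence-free as well, so
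$$
\partial_\perp(\cS G)_\perp=-\partial_\parallel(\cS G)_\parallel .
$$
Thus $(\cS\partial_\perp G)_\perp$ equals $-(\cS\partial_\parallel G)_\parallel$ up to the commutators in (\ref{S}), and its weighted norm is $\preceq\lambda^{-7/8}$. Together with (\ref{S}) and (\ref{V0}), this gives
$$
\tn\cS\cV Z\tn\preceq\lambda^{-1/4}+\lambda^{1/4}\lambda^{-3/8}\preceq\lambda^{-1/8}.
$$
So $\cS\cV$ has norm at most $\frac12$, and $Z=(1+\cS\cV)^{-1}\cS f$ has the properties in (a).

\vskip .1in
\emph{Step 3. Proof of (b).} We use Newton's method, with losses $\delta_j=2^{-j}\rho/12$, $j\ge0$. Let $\epsilon_j$ be the size of the $j$th error and let $\Lambda=\lambda e^{P^2}$. The second component of each error is divergence-free. By (a), we can cancel the error to first order with a correction $Z_j$ of size at most $(2^j\Lambda)^C\epsilon_j$, losing $\delta_j$ in radius.

After a further loss of $\delta_j$, Proposition \ref{cauchy} bounds $Z_j$ and its first two derivatives pointwise by $(2^j\Lambda)^C\epsilon_j$. It also shows that the new error $Q(Z_j,Z_j)$ satisfies
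$$
\epsilon_{j+1}\le(2^j\Lambda)^C\epsilon_j^2 .
$$
If $C_1$ is large, then $\sum_j(2^j\Lambda)^C\epsilon_j\le\lambda^{-20}$. Hence all iterates satisfy (\ref{layer}) uniformly, (a) applies at each step, and the iterates converge to the required solution.

\vskip .1in
\emph{Step 4. Proof of (c).} The map $Y$ is the flow of $(V^\sharp_\parallel,V^\sharp_\perp)$. By (\ref{layer}), this field has gauge $\preceq\lambda^{-1/2}$. So complex trajectories issuing from $\cT_{\rho/4}$, forward or backward in time, stay in $\cC_{\rho/2}$ and obey the stated bounds. Cauchy's estimate gives $|\nabla_aY|\preceq1$ on $\cT_{\rho/8}$. The new deformation matrix is $(F\circ Y)\nabla_aY$. The other entries of $\fc_{U+Z^\sharp}$ are bounded by (\ref{base}) and (\ref{layer}).
\end{proof}

\section{Exact solutions carrying a wave}\label{sec:wkb}

This section constructs an exact solution that carries a given tuned wave. The following properties are passed from one solution to the next.

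\begin{define}\label{regular}
A solution $U_n=(u,B)\in C([0,T];H^\infty)$ of (\ref{HMHD}) is \emph{$n$-regular} if the following hold in its own labels, for some gauge of frequency $\lambda_n$.
\begin{enumerate}
\item[(R1)] $|\nabla u|+|B|+|\nabla B|\le N_n^{17}$ on $\R^2\times[0,T]$.
\item[(R2)] $\fc_{U_n}$ is holomorphic and bounded by $K_n$ on $\cT_{1/K_n}$.
\item[(R3)] Let $\lambda_n^{-1/10}\le\delta<r\le1/K_n$, and let $f$ be real with $D\cdot f_2=0$. Then $\cL Z=f$ has a real divergence-free solution with $Z(0)=0$ and $\|Z\|_{r-\delta}\le L_{n+1}\|f\|_r$.
\end{enumerate}
\end{define}

These properties persist when $T$ is decreased.

\begin{prop}\label{wkb}
Let $U_n$ be $n$-regular on $[0,t_{n+1}]$, and let an $(n+1)$-tuned wave over $U_n$ be given, with weight $w$. Then there is an $(n+1)$-regular solution $U_{n+1}=U_n+(v,b)$ on $[0,t_{n+1}]$ that carries this wave. In Eulerian variables,
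\begin{equation}\label{low}
\|v(t)\|_{W^{j,q}}+\|b(t)\|_{W^{j+1,q}}\le K_{n+1}\lambda_{n+1}^{j-1},\qquad j=0,1,\quad q=2,\infty,
\end{equation}
and
\begin{equation}\label{data}
\|(v,b)(0)\|_{H^j}\le C_j\,\lambda_{n+1}^{j+1}\,w(0)\qquad\mbox{for all }j\ge0 .
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition \ref{wkb}]
Set $\lambda=\lambda_{n+1}$, $L=L_{n+1}$ and $P=N_n^{17}$. Then $U=U_n$ satisfies (\ref{base}). Fixed powers of $\lambda_n$ are $\preceq1$, and so is $w$. Until Step 5, the gauge is that of Definition \ref{regular}.

Replacing $(k,W)$ by $(k/|k(0)|,|k(0)|W)$ preserves (\ref{wave}) and (\ref{carry}), and changes the bounds in (T1) by factors at most $K_n$. So we may assume that $\xi=k(0)$ is a unit vector.

\vskip .1in
\emph{Step 1. The weight.} For all labels put $k=E^T\xi$, $m=B\cdot k$ and $|k|^2=k\cdot k$. Define the matrix
$$
\cA=|k|^2-m\,k\times{}.
$$
For real $a$ its symmetric part is $|k|^2\ge K_n^{-C}$. By (R2), on a tube of radius $K_n^{-C}$ the Hermitian part of $\cA$ is at least $K_n^{-C}$. On such a tube the coefficients (\ref{coef}), formed at the label $a$, are holomorphic and Lipschitz with constant $K_n^C$ in the gauge.

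Let $\Phi_a$ be the corresponding propagator. By (T1) and Gronwall's inequality there is $\Gamma=K_n^C$ such that, on $\cT_{1/\Gamma}$,
\begin{equation}\label{Phi}
\|\Phi_a(t,t')\|\le K_n^C\,\frac{w(a,t)}{w(a,t')},\qquad w(a,t):=w(t)\,e^{-\Gamma(2-t)|\Rea a|_*},
\end{equation}
for $t'\le t$. The weight $w(a,t)$ is nondecreasing in $t$ and is $\preceq1$ in $L^2\cap L^\infty$. It changes by a bounded factor over distances $1/\Gamma$ in the gauge. The envelope
$$
\chi(a)=\exp\big(-\Gamma^2(a_\parallel^2+\lambda_n^2a_\perp^2)\big)
$$
satisfies $|\chi(a)|\,w(0)\le Cw(a,0)$ on $\cT_{1/\Gamma}$. On this tube $\partial_tE$ and $\partial_tB$ are $\preceq1$, by (R2) and the equations.

\vskip .1in
\emph{Step 2. Profiles.} A profile is a function $f(a,\vartheta,t)$, $2\pi$-periodic in $\vartheta$, that is holomorphic for $a\in\cT_r$ and $|\Ima\vartheta|<r$. We shall substitute $\vartheta=\lambda\,\xi\cdot a$. Accordingly, in $\cL$, in $Q$ and in the divergence we replace $D$ by
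$$
\DD=D+\lambda k\,\partial_\vartheta .
$$
Identities valid for $D$ remain valid for $\DD$, as one sees by substituting $\vartheta=\lambda\,\xi\cdot a+\vartheta_0$.

Write $f=\bar f+\tilde f$, where $\bar f$ is the mean in $\vartheta$. The operator $\cL$ respects this splitting. We measure $\bar f$ by $\|\bar f\|=\|\bar f\|_r$, and $\tilde f$ by $|\tilde f|_w=\sup|\tilde f|/w(a,t)$. For a divergence-free $Z=(v,b)$ and an error $R=(R_1,R_2)$, set
\begin{align*}
\cN(Z)&=\lambda|\tilde v|_w+\lambda^2|\tilde b|_w+\lambda^{3/2}\|\bar Z\|,\\
\cE(R)&=\lambda|\tilde R_1|_w+|\tilde R_2|_w+\lambda^{3/2}\|\bar R\| .
\end{align*}

We start from $r=1/\Gamma$ and make $J=\lceil N_n^{40}\rceil$ corrections. In each estimate below the radius decreases by a bounded multiple of $\delta=(C\Gamma J)^{-1}$, so it always exceeds $1/(2\Gamma)$. We leave it out of the notation. Since $\delta\ge\lambda_n^{-1/10}$, (R3) is available. Moreover $D$, $\partial_\vartheta$ and the passage from $L^2$ to $L^\infty$ cost factors $\preceq1$. The exponents in $\preceq$ do not depend on the number of the correction.

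If $\tilde f$ is divergence-free, then
\begin{equation}\label{trans}
\lambda\,k\cdot\tilde f=-\partial_\vartheta^{-1}D\cdot\tilde f .
\end{equation}
So the operator $\tilde f\cdot\DD$ costs no factor $\lambda$. Suppose $\cN(Z)=\cN(Z')=1$, and consider $Q(Z,Z')$. Products of two oscillating parts are $\preceq\lambda^{-2}w(a,t)$. Products of a mean and an oscillating part have mean zero and are $\preceq\lambda^{-3/2}w(a,t)$. Products of two means are $\preceq\lambda^{-3}$ in $\|\cdot\|$. This includes the Hall term, whose extra derivative is compensated by the smaller size of $\tilde b$. Hence
\begin{equation}\label{Q}
\cE(Q(Z,Z'))\preceq\lambda^{-1/2}\,\cN(Z)\,\cN(Z').
\end{equation}

\vskip .1in
\emph{Step 3. The linear problem.} Let $\DD\cdot R_2=0$. We claim that there is a divergence-free $Z=(v,b)$ with $Z(0)=0$ such that, for a suitable pressure,
\begin{equation}\label{par}
\cN(Z)+\sup|\partial_tb|\preceq\cE(R),\qquad \cE(\cL Z-R)\preceq\lambda^{-1}\cE(R).
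\end{equation}
The mean part is solved exactly by (R3), and $\partial_t\bar b$ is bounded by its equation. So let $\bar R=0$ and $\cE(R)=1$. In this step $O(\epsilon)$ denotes a profile of mean zero with $|\cdot|_w\preceq\epsilon$.

Let $\Pi_0f=f-|k|^{-2}(k\cdot f)k$. The profile
$$
\Pi f=-\lambda^{-1}\DD\times\big(|k|^{-2}k\times\partial_\vartheta^{-1}f\big)
$$
is divergence-free, and $\Pi f=\Pi_0f+O(\lambda^{-1}|f|_w)$. First solve
$$
\partial_t\mathsf b_1-\lambda^2\cA\,\partial_\vartheta^2\mathsf b_1=R_2,\qquad \mathsf b_1(0)=0,
$$
for each Fourier mode in $\vartheta$. The lower bound on $\cA$ and the monotonicity of the weight give $\mathsf b_1=O(\lambda^{-2})$ and $\partial_t\mathsf b_1=O(1)$.

Next find $z$ and a scalar $\pi$ with $k\cdot z=0$, $z(0)=0$ and
\begin{equation}\label{z}
\partial_tz+z\cdot Du+m^2\cA^{-1}z=R_1+\lambda m\,\partial_\vartheta\Pi_0\mathsf b_1+\pi k .
\end{equation}
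Write $z=\Omega k^\perp/|k|^2+We_3$. Then $k\times z=\Omega e_3-Wk^\perp$ and
$$
m^2\cA^{-1}z=d\,z+c\,|k|^{-2}k\times z .
$$
Also $k^\perp\cdot(\partial_tz+z\cdot Du)=\partial_t\Omega$. So the products of (\ref{z}) with $k^\perp$ and $e_3$ form the system (\ref{wave}) at the label $a$, with a force $O(\lambda^{-1})$. The remaining component defines $\pi$. By (\ref{Phi}), the profiles $z$, $\partial_tz$ and $\pi$ are $O(\lambda^{-1})$. Finally set
\begin{equation}\label{Z}
\mathsf b=\mathsf b_1-\lambda^{-1}m\,\cA^{-1}\partial_\vartheta^{-1}z,\qquad Z=(\Pi z,\Pi\mathsf b),\qquad q=-\lambda^{-1}\partial_\vartheta^{-1}\pi .
\end{equation}
Then $\mathsf b=O(\lambda^{-2})$ and $\partial_t(\mathsf b-\mathsf b_1)=O(\lambda^{-2})$. Since $\cA$ commutes with $\Pi_0$,
\begin{align*}
(\cL Z)_1+\DD q&=\partial_tz+z\cdot Du-\lambda m\,\partial_\vartheta\Pi_0\mathsf b-\pi k+O(\lambda^{-2})\\
&=R_1+O(\lambda^{-2}),\\
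(\cL Z)_2&=\Pi_0\big(\partial_t\mathsf b_1-\lambda^2\cA\,\partial_\vartheta^2\mathsf b\big)-\lambda m\,\partial_\vartheta z+O(\lambda^{-1})\\
&=\Pi_0R_2+O(\lambda^{-1}).
\end{align*}
By (\ref{trans}), $\Pi_0R_2=R_2+O(\lambda^{-1})$. This proves (\ref{par}).

\vskip .1in
\emph{Step 4. Iteration.} Starting from the initial amplitude of the given wave, let $(\Omega_a,W_a)=\Phi_a(t,0)(\Omega,W)(0)$ and
$$
z^0=\lambda^{-1}\chi(a)\Big(\Omega_a\frac{k^\perp}{|k|^2}+W_ae_3\Big)\sin\vartheta .
$$
This profile solves (\ref{z}) with $R=0$ and $\mathsf b_1=0$. Define $Z^0=(v^0,b^0)$ from it by (\ref{Z}). The calculation in Step 3 gives
$$
\cN(Z^0)\preceq1,\qquad |\partial_tb^0|\preceq\lambda^{-2},\qquad \cE(\cL Z^0)\preceq\lambda^{-1}.
$$

Given $Z^j$, let $R^j=\cL Z^j+Q(Z^j,Z^j)$, including the accumulated pressure. Its second component is divergence-free. Apply Step 3 to $R^j$, call the result $Z$, and put $Z^{j+1}=Z^j-Z$. Then
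$$
R^{j+1}=(R^j-\cL Z)-Q(Z^j,Z)-Q(Z,Z^j)+Q(Z,Z).
$$
By (\ref{Q}), (\ref{par}) and induction, $\cE(R^j)\le\lambda^{-2(j+1)/5}$ for $j\le J$. Moreover $Z^J=(v^J,b^J)$ satisfies
\begin{equation}\label{close}
\cN(Z^J-Z^0)+\sup|\partial_tb^J|\preceq\lambda^{-2/5},\qquad Z^J(0)=Z^0(0).
\end{equation}
All these profiles are real for real $a$ and $\vartheta$.

\vskip .1in
\emph{Step 5. The exact solution.} Substitute $\vartheta=\lambda\,\xi\cdot a$, and pass to the gauge with direction $\xi$ and frequency $\lambda$. On its domain $\cC_\rho$ we have $|\Ima a|\le2\rho$ and $|\Ima\vartheta|\le\rho$, well inside the domain of the profiles. By (\ref{close}) and (\ref{trans}), $Z^J$ is a layer on $\cC_\rho$. Its error is $\preceq\lambda^{-2J/5}$, and $J\ge N_n^6P^2$. Proposition \ref{lin}(b) therefore gives an exact solution
$$
U_{n+1}=U_n+Z^J+Z'\in C([0,t_{n+1}];H^\infty).
$$

By Proposition \ref{cauchy}, $Z'$ and its first two spatial derivatives are at most $\lambda^{-10}$ in $L^2\cap L^\infty$ on the real plane. By the equations, the time derivative of its magnetic part is at most $\lambda^{-9}$. Now (\ref{low}) follows from $\cN(Z^J)\preceq1$, because only derivatives of the oscillating parts cost a factor $\lambda$. At $t=0$ the increment is $Z^0(0)$, which gives (\ref{data}).

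By (\ref{close}), the gradient of the velocity increment is
$$
\chi(a)\Big(\Omega_a\frac{k^\perp}{|k|^2}+W_ae_3\Big)\otimes k\,\cos\vartheta,
$$
up to an error $\preceq\lambda^{-2/5}$. By (\ref{Phi}) it is at most $\lambda_nM_{n+1}N_{n+1}^{16}$, and (R1) follows.

By Proposition \ref{lin}(c), the new reference particle has old label $Y(0,t)$, with $|Y(0,t)|\preceq\lambda^{-1}$ and phase $|\vartheta|\preceq\lambda^{-1/2}$. The profile just displayed, $\fc_{U_n}$ and $\partial_tB$ have Lipschitz constants $\preceq1$ in $(a,\vartheta)$. Also $|\partial_tY|\preceq\lambda^{-1}$. Comparing with the values at $(a,\vartheta)=(0,0)$, and using (\ref{low}) and (\ref{close}) for the magnetic increment, we obtain (\ref{carry}) with index $n+1$.

Property (R2) follows from Proposition \ref{lin}(c), since $L^C\le K_{n+1}$. To prove (R3), let $\lambda^{-1/10}\le\delta<r\le1/K_{n+1}$. Compose the force with $Y^{-1}$, apply Proposition \ref{lin}(a), restrict the solution to a tube, and compose it with $Y$. Each of these four operations is possible with a loss $\delta/4$, because $\lambda^{-1/8}$ and $|Y^{\pm1}-a|_*$ are much smaller than $\delta$. The resulting constant is at most
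$$
\lambda_{n+1}^2\exp(CN_n^{34})\le\exp(N_{n+1}^{2/5})=L_{n+2}.
$$
Thus $U_{n+1}$ is $(n+1)$-regular.
\end{proof}

\section{Finite-time blow-up}\label{sec:main}

We now combine Propositions \ref{ode} and \ref{wkb}. We use the local theory of \cite{CWW} with $d=2$ and $\alpha=1$. It states that divergence-free data in $H^\sigma$, $\sigma>2$, have a unique solution in $H^\sigma$ on a time interval that depends only on their norm. The estimates in the proof of \cite[Proposition 2.1]{CWW} give
\begin{equation}\label{apriori}
\frac d{dt}\|U\|_{H^\sigma}^2\le C\big(1+\|\nabla u\|_{L^\infty}+\|\nabla B\|_{L^\infty}^2\big)\|U\|_{H^\sigma}^2 .
\end{equation}
In particular, the maximal time of existence for data in $H^\infty$ does not depend on $\sigma$.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1. The first solution.} After a small change in the norms of the theorem, we may assume that $\bar U=(\bar u_0,\bar B_0)$ has compactly supported Fourier transform, and that the planar part $\beta$ of $\bar B_0(0)$ is not zero. Let $\nu$ be the unit vector with $\beta\cdot\nu=0$ and $\beta\cdot\nu^\perp>0$. We may also assume that
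\begin{equation}\label{turn}
\nu\cdot\big(\Delta\bar B_0-\nabla\times(\bar B_0\cdot\nabla\bar B_0)\big)(0)>0 .
\end{equation}
Indeed, take a planar divergence-free Schwartz field $\mathcal B$, with compactly supported Fourier transform, such that $\Delta\mathcal B(0)$ is a large positive multiple of $\nu$. Add $\epsilon^2\mathcal B(x/\epsilon)$ to $\bar B_0$. This is small in $H^{1+\gamma}\cap C^{1+\gamma}$ for small $\epsilon$. The curl of a planar field is vertical, so the left side of (\ref{turn}) changes by $\nu\cdot\Delta\mathcal B(0)+O(\epsilon)$.

Regarded as independent of time, $\bar U$ satisfies (\ref{base}) for some $P$ and $L$. Fix an admissible $\lambda$. The error of $\bar U$ in (\ref{HMHD}) tends to zero in $\cY(\rho)$ as $T\to0$. So Proposition \ref{lin}(b), with $Z^\sharp=0$, gives a solution $U_0$ with data $\bar U$ on some interval $[0,T]$. By (c), $U_0$ itself satisfies (\ref{base}) with fixed constants. Applying (a) to $U_0$, with $Z^\sharp=0$ and $\lambda=\lambda_0$, we see that $U_0$ is $0$-regular for all large $N_0$.

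\vskip .1in
\emph{Step 2. The first wave.} For a wave over any solution, the equation for $B$ gives
$$
\dot m=k\cdot\big(\Delta B-\nabla\times(B\cdot\nabla B)\big)(X(0,t),t).
$$
Choose $t_1<\min\{\varepsilon,T\}$ small and independent of $N_0$. Take the wave over $U_0$ such that, at time $t_1$,
$$
|k|=1,\qquad m=0,\qquad \beta_0\cdot k^\perp>0,\qquad (\Omega,W)=(-N_1^7,N_1^{16}).
$$
By (\ref{turn}) and continuity, $\dot m>0$ on $[0,t_1]$, so $c\le0$ there. Since $\Phi$ is close to the identity, $W>0$. Hence $e^{\int_0^td}\,\Omega$ decreases, which gives (T2). For large $N_0$ this wave is $1$-tuned, with $w\equiv2N_1^{16}$.

\vskip .1in
\emph{Step 3. The cascade.} Apply Propositions \ref{wkb} and \ref{ode} alternately. The hypothesis (\ref{old}) holds at each stage, by (R1) and by summing the bounds on $\dot\beta_j-\dot\beta_{j-1}$ in (\ref{carry}). We obtain solutions $U_n$ on $[0,t_n]$, $n\ge1$, where $t_n$ decreases to some $t_\infty\in(0,\varepsilon)$. By (\ref{carry}), (T1) and (T2),
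\begin{equation}\label{big}
|g_n(t_n)|\ge N_n^{16}/L_{n-1}-M_n-1\to\infty .
\end{equation}
For $n\ge1$, (\ref{data}) and Proposition \ref{ode} give
$$
\|U_{n+1}(0)-U_n(0)\|_{H^j}\le C_j\exp\big((j+1)N_n^{1/2}-N_n^{3/4}\big).
$$
So $U_n(0)$ converges in every $H^j$ to a divergence-free pair $(u_0,B_0)$.

Let $0<\gamma'<1$. By (\ref{low}) and interpolation, the norm of $U_{n+1}-U_n$ in
$$
(H^{\gamma'}\cap C^{\gamma'})\times(H^{1+\gamma'}\cap C^{1+\gamma'})
$$
is at most $CK_{n+1}\lambda_{n+1}^{\gamma'-1}$, for all $n\ge0$ and $t\le t_\infty$. These bounds are summable, and their sum tends to zero as $N_0\to\infty$. Thus $(u_0,B_0)$ is as close to the given data as required.

\vskip .1in
\emph{Step 4. Blow-up.} Let $U$ be the smooth solution with data $(u_0,B_0)$, and let $T'<T^*$. The difference $Z=U_n-U=(v,b)$ satisfies $\cL Z+Q(Z,Z)=0$, linearized about $U$. In the Eulerian $H^3$ energy estimate, the transport terms and the Hall terms cancel at the top order. In the remaining terms, a factor $\|\nabla b\|_{H^3}$ is absorbed by the diffusion. This gives
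$$
\frac d{dt}\|Z\|_{H^3}^2\le C\big(\|Z\|_{H^3}^2+\|Z\|_{H^3}^4\big)\qquad\mbox{for }t\le\min\{T',t_n\},
$$
where $C$ depends only on the norm of $U$ in $C([0,T'];H^5)$. Hence $\|U_n-U\|_{H^3}\to0$ uniformly on these intervals.

If $T^*>t_\infty$, we could choose $T'>t_\infty$. Then $g_n(t_n)$ would be bounded, contrary to (\ref{big}). So $T^*\le t_\infty<\varepsilon$.

On $[0,T^*)$ we have $U=\lim U_n$, and Step 3 gives the H\"older bounds of the theorem. In particular $\nabla B$ is bounded. If $\|\nabla u\|_{L^\infty}$ were integrable on $[0,T^*)$, then (\ref{apriori}) would extend $U$ beyond $T^*$. The theorem is proved.
\end{proof}

\appendix
\section{Spaces of analytic functions}

This appendix collects the definitions and the elementary facts used in Sections \ref{sec:lin} and \ref{sec:wkb}.

Fix a unit vector $\xi\in\R^2$ and $\lambda\ge1$. For $a\in\mathbb C^2$ set $a_\parallel=\xi^\perp\cdot a$ and $a_\perp=\xi\cdot a$. These are the coordinates along and across the fronts of the phase $\xi\cdot a$. The same subscripts are used for derivatives and for components of vectors. The \emph{gauge} with direction $\xi$ and frequency $\lambda$, and the associated derivatives, are
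$$
|a|_*=\max\{|a_\parallel|,\lambda|a_\perp|\},\qquad \partial_*=(\partial_\parallel,\lambda^{-1}\partial_\perp).
$$
We use the tubes and the slowly shrinking tubes
$$
\cT_r=\{a:|\Ima a|_*<r\},\qquad \cC_r=\{(a,t):|\Ima a|_*+\lambda^{-1/8}t<r,\ 0\le t\le T\}.
$$
Holomorphy refers to the variable $a$. A function is called real if it is real for real $a$. We write $f_h=f(\cdot+h)$.

\begin{define}
For $t\le T$, set
\begin{align*}
\|(v,b)\|_{\cX_t}&=\|(v,b)\|_{L^\infty(0,t;L^2)}+\|\nabla_ab\|_{L^2(0,t;L^2)},\\
\|(f_1,f_2)\|_{\cY_t}&=\|f_1\|_{L^1(0,t;L^2)}+\|f_2\|_{L^2(0,t;H^{-1})}.
\end{align*}
The norms $\|f\|_{\cX(r)}$ and $\|f\|_{\cY(r)}$ are the suprema of $\|f_{ih}\|_{\cX_t}$ and $\|f_{ih}\|_{\cY_t}$ over all $h\in\R^2$ and $t$ with $(ih,t)\in\cC_r$. On $\cT_r$ we use
$$
\|f\|_r=\sup_{0\le t\le T}\ \sup_{h\in\R^2,\ |h|_*<r}\|f_{ih}(t)\|_{L^2}.
$$
\end{define}

\begin{prop}\label{cauchy}
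Let $f$ be holomorphic on $\cT_r$ and let $0<\delta<r$. Let $Y$ be holomorphic on $\cT_{r-\delta}$, with $|Y(a)-a|_*\le\delta/4$. Then
$$
\delta\|\partial_*f\|_{r-\delta}+\|f\circ Y\|_{r-\delta}+\delta\lambda^{-1/2}\sup_{\cT_{r-\delta}}|f|\le C\|f\|_r .
$$
\end{prop}

\begin{proof}
Let $a\in\cT_{r-\delta}$. By Cauchy's formula and the mean value property, each of $\delta^2|\partial_*f(a)|^2$, $|f(Y(a))|^2$ and $|f(a)|^2$ is at most a constant times the average of $|f|^2$ over the polydisc $|a'-a|_*<\delta$. Integrating in $\Rea a$ gives the first two bounds. The average is at most $C\lambda\delta^{-2}\|f\|_r^2$, which gives the third.
\end{proof}

The proposition applies at each fixed time, hence also on $\cC_r$. Cauchy's estimate for $\partial_*$ also holds in weighted supremum norms, provided that the weight varies by a bounded factor on these polydiscs.

\begin{thebibliography}{99}

\bibitem{ADFL} M. Acheritogaray, P. Degond, A. Frouvelle and J.-G. Liu, Kinetic formulation and global existence for the Hall-Magneto-hydrodynamics system, {\it Kinet. Relat. Models \bf 4} (2011), 901--918.

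\bibitem{AB} L. Alp\"oge and T. Buckmaster, Blowup for the Euler equations with smooth forcing, preprint, 2026.

\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, Finite-time singularity formation for the three-dimensional Euler equations, arXiv:2611.26772.

\bibitem{BK} H. Bae and K. Kang, On the existence and temporal asymptotics of solutions for the two and half dimensional Hall MHD, arXiv:2111.01344.

\bibitem{CWY} C. Cao, J. Wu and B. Yuan, The 2D incompressible magnetohydrodynamics equations with only magnetic diffusion, {\it SIAM J. Math. Anal. \bf 46} (2014), 588--602.

\bibitem{CDL} D. Chae, P. Degond and J.-G. Liu, Well-posedness for Hall-magnetohydrodynamics, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \bf 31} (2014), 555--565.

\bibitem{CWW} D. Chae, R. Wan and J. Wu, Local well-posedness for the Hall-MHD equations with fractional magnetic diffusion, arXiv:1404.0486.

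\bibitem{CW} D. Chae and S. Weng, Singularity formation for the incompressible Hall-MHD equations without resistivity, arXiv:1312.5519.

\bibitem{CWo} D. Chae and J. Wolf, On partial regularity for the 3D nonstationary Hall magnetohydrodynamics equations on the plane, {\it SIAM J. Math. Anal. \bf 48} (2016), 443--469.

\bibitem{CLM} D. C\'ordoba, A. La\'in-Sanclemente and L. Mart\'inez-Zoroa, Finite-time singularity via multi-layer degenerate pendula for the 2D Boussinesq equation with uniform $C^{1,\sqrt{4/3}-1-\epsilon}\cap L^2$ force, arXiv:2505.20988.

\bibitem{CM} D. C\'ordoba and L. Mart\'inez-Zoroa, Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force, preprint, 2023.

\bibitem{DY} M. Dai and X. Yang, Finite-time blowup for 3D ideal magnetohydrodynamics system, arXiv:2612.33520.

\bibitem{DT} R. Danchin and J. Tan, The global solvability of the Hall-magnetohydrodynamics system in critical Sobolev spaces, arXiv:1912.09194.

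\bibitem{EP} T. M. Elgindi and F. Pasqualotto, From instability to singularity formation in incompressible fluids, preprint, 2023.

\bibitem{JO} I.-J. Jeong and S.-J. Oh, On the Cauchy problem for the Hall and electron magnetohydrodynamic equations without resistivity I: illposedness near degenerate stationary solutions, arXiv:1902.02025.

\bibitem{Ni} T. Nishida, A note on a theorem of Nirenberg, {\it J. Differential Geom. \bf 12} (1977), 629--633.

\bibitem{OAI} OpenAI, Finite time blowup for the Euler equation, preprint, 2026.

\bibitem{RY} M. M. Rahman and K. Yamazaki, Remarks on the global regularity issue of the two and a half dimensional Hall-magnetohydrodynamics system, arXiv:2206.12026.

\bibitem{SWZ} F. Shao, D. Wei and Z. Zhang, Finite-time blow-up for axisymmetric Euler equations with swirl, arXiv:2612.10322.

\bibitem{Zh} F. Zheng, Finite-time blowup of the Euler equation without forcing, arXiv:2610.02509.

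\end{thebibliography}
\end{document}
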